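\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\sq}{\square}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Doubling Zeta Integrals and Nonvanishing of Theta Lifts for Real Dual Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the doubling zeta integral of an irreducible representation $\pi$ of a real symplectic, metaplectic or unitary group. Let $V$ be a quadratic or Hermitian space whose Siegel--Weil point is nonnegative. We prove that the normalized zeta integral is nonzero on the Siegel--Weil sections of $V$ exactly when $\pi$ has a nonzero theta lift to the isometry group of $V$. This settles the remaining case of a conjecture of Gan, Qiu and Takeda.

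Consequently their criterion for the nonvanishing of a global theta lift, in terms of local lifts and one $L$-value, holds over every number field with no change of signatures. We also prove a multiplicity one theorem for degenerate principal series, and we remove the nonvanishing hypothesis from a unitarity theorem of He.
\end{abstract}

\section{Introduction}
Let $(G,H)$ be one of the real dual pairs
$$\mathrm{(S)}\ \ (Sp_N(\mb R),O(p,q)),\qquad \mathrm{(U)}\ \ (U(n_1,n_2),U(p,q)),\quad n_1+n_2=N.$$
Put $\kappa=2$ in case (S) and $\kappa=1$ in case (U), and set
$$d=N+\kappa-1,\qquad m=p+q,\qquad s_0=\frac{m-d}{2}.$$
Regard the space $W$ defining $G$ as a real symplectic space. Let $MG$ be the preimage of $G$ in its metaplectic group and let $\omega_1$ be the Fock module. Write $\omega_p=\omega_1^{\otimes p}$, and write $\bar\omega_q$ for the contragredient of $\omega_q$. The oscillator representation of the pair is $\omega_{p,q}=\omega_p\otimes\bar\omega_q$. In case (U), the normalization by a splitting character differs from this one by a character twist, which affects none of our statements.

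Lie algebras are complexified, and all vectors are finite under a maximal compact subgroup. Let $\pi$ be an irreducible Harish-Chandra module on which the kernel of $MG\to G$ acts as it does on $\omega_{p,q}$. Its theta lift $\theta_{p,q}(\pi)$ is nonzero if and only if $\pi$ is a quotient of $\omega_{p,q}$ (see \cite{howe}).

Let $G^\sq\supset G\times G$ be the isometry group of the sum of $W$ and its negative, and let $P$ be the stabilizer of the diagonal. The signature $(p,q)$ determines a unitary character $\chi$ and a degenerate principal series $I(s)$ of $MG^\sq$, induced from $\chi|\det|^s$ on $MP$. The Siegel--Weil sections form a submodule $R(p,q)\subset I(s_0)$. The signatures which give the same $I(s_0)$ are the nonnegative pairs among
$$(p_k,q_k)=(p+\kappa k,\ q-\kappa k)\qquad(k\in\mb Z).$$
The doubling zeta integral is the equivariant map $Z(s):I(s)\to\pi\boxtimes\pi^\vee$ obtained by meromorphic continuation from
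$$\langle Z(s)f,\ x^\vee\otimes x\rangle=\int_G f(g,1)\,\langle\pi^\vee(g)x^\vee,x\rangle\,dg .$$
Put $Z^*(s)=Z(s)/L(s+\frac12,\pi\times\chi)$. By \cite{yamana}, $Z^*(s)$ is entire on standard sections, and it is nonzero on $I(s)$ at every $s$ with $\Re(s)\ge0$. These objects are defined over every local field.

In the Rallis inner product formula, $Z^*(s_0)$ appears only through its restriction to the Siegel--Weil sections. If this restriction is nonzero, so is the theta lift. Gan, Qiu and Takeda conjectured the converse for $s_0>0$ (\cite[Section 11]{gqt}). They proved it over nonarchimedean fields, and over archimedean fields except for the pairs (S) and (U) with $m>d+1$. For those pairs they could conclude only that $Z^*(s_0)$ is nonzero on $R(p_k,q_k)$ for {\it some} $k$. Special classes of $\pi$ have been treated, among them sufficiently regular discrete series by Li \cite{li90} and discrete series of unitary groups by Ichino \cite{ichino}; see also \cite{he01}. To our knowledge the general case has remained open.

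\begin{thm}[Main Theorem]\label{main}
Let $(G,H)$ be of type {\rm (S)} or {\rm (U)} with $m\ge d$, and let $\pi$ be irreducible. Then $\theta_{p,q}(\pi)\ne0$ if and only if $Z^*(s_0)$ is nonzero on $R(p,q)$.
\end{thm}

Because this case was missing, the global criterion of \cite{gqt} in general produces a nonzero lift only after the space has been modified at the real places. No modification is needed.

\begin{thm}\label{global}
Let $(G(W),H(V))$ be a symplectic--orthogonal, orthogonal--symplectic or unitary dual pair over a number field, with metaplectic covers where necessary. Let $N=\dim W$ and $m=\dim V$. Let $d$ be $N+1$, $N-1$ or $N$ respectively, and put $s_0=(m-d)/2$. Suppose $d<m\le 2d$ and the Witt index of $V$ is at most $N$. Let $\pi$ be an irreducible cuspidal representation of $G(W)$ whose lifts to the smaller spaces in the Witt tower of $V$ vanish. Then the global theta lift of $\pi$ to $H(V)$ is nonzero if and only if
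\begin{enumerate}
\item the local lift of $\pi_v$ to $H(V_v)$ is nonzero at every place $v$;
\item the complete $L$-function satisfies $L(s_0+\frac12,\pi\times\chi_V)\ne0$.
\end{enumerate}
\end{thm}
{\it Remarks:}
\begin{enumerate}
\item In the Main Theorem, $\pi$ need not be unitary and the zeta integral need not converge at $s_0$.
\item The set of $k$ with $\theta_{p_k,q_k}(\pi)\ne0$ is always an interval (Theorem \ref{interval}). For $\Re(s)\ge0$, every equivariant map $I(s)\to\pi\boxtimes\pi^\vee$ is a multiple of $Z^*(s)$ (Theorem \ref{one}). The $p$-adic form of the last statement was conjectured by Kudla and Rallis \cite{kr05} and proved by Droschl \cite{droschl} for all $s$. We do not treat the reducibility points with $\Re(s)<0$, nor quaternionic pairs.
\item For unitary $\pi$, and when it converges, $Z(s_0)$ on $R(p,q)$ is the Hermitian form $(,)_\pi$ of Li \cite{li89}. He proved its positivity under a growth condition, and deduced that $\theta_{p,q}(\pi)$ is unitary if $(,)_\pi\ne0$ (\cite{he}). Corollary \ref{unitary} removes that proviso for our pairs.
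\end{enumerate}

The plan of the proof has a parallel in \cite{he}. There the mixed model is used to write the oscillator representation as a tensor product. One factor is kept explicit. Of the rest only a bound is remembered, namely temperedness, and positivity is proved for everything which obeys the bound. We do the same with a bound on weights. The mixed model with $r$ hyperbolic planes makes $\pi$ a quotient of $\omega_{p+r}\otimes\bar\omega_{q+r}$. We keep the first factor. Of the second we remember only that its weights are at most $-(q-r)/2$, as those of $\bar\omega_{q-r}$ would be. Thus $\pi$ behaves, on one side, as if it occurred for the signature $(p+r,q-r)$. This turns out to be enough to compare the zeta integrals of neighboring signatures.

In Part I we prove a descent theorem for tensor products of modules with bounded weights. It is modeled on the degree argument of Howe \cite{howe}, but does without the group $H$. In Part II we bring in the mixed model and pass to the doubled group. In Part III we compare orders of vanishing of $Z^*(s)$. The theorems above are deduced in Part IV.

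\section{Part I: A Descent Theorem}
\subsection{Levels and Degrees}
Write $E=W\otimes_{\mb R}\mb C=A\oplus A^*$, with $\omega_1=\Sym(A)$, and $\f g=\f p^-\oplus\f k\oplus\f p^+$. In case (S),
$$\f k=\f{gl}(A),\qquad \f p^+=\Sym^2A.$$
In case (U),
$$A=A_1\oplus A_2,\qquad \f k=\f{gl}(A_1)\oplus\f{gl}(A_2),\qquad \f p^+=A_1\otimes A_2 .$$
Call the $A_i$ the {\it blocks}; in case (S) the only block is $A_1=A$. Choose a basis $e_j$ of $A$ adapted to the blocks, with dual basis $e_j^*$. Let $e_{lj}\in\f k$ be the matrix units, with $e_{lj}=0$ when $l$ and $j$ lie in different blocks. The coordinates of a weight are the eigenvalues of the $e_{jj}$. A {\it partition} $\lambda$ will mean one partition for each block. Its total size is $|\lambda|$, and $F_\lambda$ is the corresponding polynomial representation of $\f k$.

\begin{defn}
Let $M$ be a $\f g$-module which is a direct sum of finite dimensional irreducible $\f k$-modules. It is positive of level $u\in\mb C$ if all coordinates of all its weights lie in $u/2+\mb Z_{\ge0}$. It is negative of level $v\in\mb C$ if they lie in $-v/2-\mb Z_{\ge0}$.
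\end{defn}
The level is part of the data. After shifting by it, the $\f k$-types of a positive module are of the form $F_\lambda$, and those of a negative module are of the form $F_\mu^*$. We give them the degrees $|\lambda|$ and $|\mu|$. In a positive module $\f p^\pm$ changes the degree by $\pm2$, and in a negative module by $\mp2$. Let
$$N_u^+(\lambda)=\Sym(\f p^+)\otimes F_\lambda,\qquad N_v^-(\mu)=\Sym(\f p^-)\otimes F_\mu^*$$
be the generalized Verma modules of levels $u$ and $v$. Each has a unique maximal proper submodule.

Let $M^+$ be positive of level $u$ and $M^-$ negative of level $v$. Grade $M^+\otimes M^-$ by total degree. Its $\f k$-types have highest weights $\frac{u-v}{2}+\sigma$, with $\sigma$ integral. We call this {\it the type $\sigma$} and put $|\sigma|=\sum|\sigma_j|$. The positive entries of $\sigma$ form a partition $\sigma^+$, and the absolute values of its negative entries form a partition $\sigma^-$. Define
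$$D=-\sum_{l,j}\Bigl(e_{lj}-\frac u2\delta_{lj}\Bigr)\otimes\Bigl(e_{jl}+\frac v2\delta_{lj}\Bigr).$$

\begin{lem}\label{D}
Suppose the type $\sigma$ occurs in $F_\lambda\otimes F^*_\mu$. Then $|\sigma|\le|\lambda|+|\mu|$. If equality holds, then $(\lambda,\mu)=(\sigma^+,\sigma^-)$ and $\sigma$ occurs once. Otherwise $D$ is bijective on the $\sigma$-isotypic part.
\end{lem}
Proof: Embed $F_\lambda\otimes F_\mu^*$ in $A^{\otimes|\lambda|}\otimes (A^*)^{\otimes|\mu|}$. There $D=\sum c^*c$, where $c$ runs over the blockwise contractions of a factor $A$ with a factor $A^*$. So $D$ is semisimple and its kernel consists of the traceless tensors. The traceless part of $F_\lambda\otimes F_\mu^*$ is zero or irreducible, of the type with $(\sigma^+,\sigma^-)=(\lambda,\mu)$ (see \cite{koike}). Every other constituent occurs in a tensor space with fewer factors, and hence has smaller $|\sigma|$. Q.E.D.

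\begin{lem}\label{gen}
\begin{enumerate}
\item A $\f g$-map on $M^+\otimes M^-$ which vanishes in degrees less than $e$ vanishes on the degree $e$ part of $\f p^+M^+\otimes M^-+M^+\otimes\f p^-M^-$.
\item If $M^\pm=\Sym(\f p^\pm)Y^\pm$ for graded subspaces $Y^\pm$, then $Y^+\otimes Y^-$ generates $M^+\otimes M^-$.
\item $N_u^+(0)\otimes N^-_v(0)\cong U(\f g)\otimes_{U(\f k)}\mb C(1\otimes1)$. A fixed element of $\Sym(\f p^+)\otimes\Sym(\f p^-)$ equals $z(u,v)(1\otimes1)$ for a polynomial $z$ with values in $U(\f g)$.
\end{enumerate}
\end{lem}
Proof: For $X\in\f p^+$ we have $Xx\otimes y=X(x\otimes y)-x\otimes Xy$. Both $x\otimes y$ and $x\otimes Xy$ have lower degree than $Xx\otimes y$. The same holds for $\f p^-$ and the second factor. This gives (1), and (2) by induction on the degree. It also shows that the Poincar\'e--Birkhoff--Witt monomials applied to $1\otimes1$ are related to the monomials of $\Sym(\f p^+)\otimes\Sym(\f p^-)$ by a unitriangular matrix, polynomial in $u$ and $v$. This gives (3). Q.E.D.\\

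The module $\omega_p$ is positive of level $p$. It is a direct sum of irreducible modules $L_p(\lambda)$, the simple quotients of the $N^+_p(\lambda)$. By \cite{kv}, the partitions which occur are described as follows:
\begin{equation}\label{columns}
\begin{array}{ll}
\mathrm{(S)}&\mbox{the first two columns of $\lambda$ have total length at most $p$;}\\
\mathrm{(U)}&\mbox{the two partitions in $\lambda$ have at most $p$ rows in total.}
\end{array}
\end{equation}
Let $\mc U_p$ be the class of direct sums of these $L_p(\lambda)$. Define $\bar{\mc U}_q$ in the same way from $\bar\omega_q$.

\subsection{Lowering the Degree}
Let $C=\sum\xi_i\otimes\xi^i$, for dual bases of $\f g$ under $(\xi,\eta)=\frac12\tr_E(\xi\eta)$. Define $\f g$-endomorphisms
$$B=C+\frac u2\ \mbox{ of }E\otimes M^+,\qquad B=C+\frac v2\ \mbox{ of }E\otimes M^-,$$
and denote their images by $\partial M^+$ and $\partial M^-$. The $\f k$-part of $C$ is $\sum e_{lj}\otimes e_{jl}$. Hence
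\begin{equation}\label{B}
\begin{split}
B(e_j^*\otimes x)&=-\sum_l e_l^*\otimes\Bigl(e_{lj}-\frac u2\delta_{lj}\Bigr)x+\sum_l e_l\otimes Y_{lj}x\qquad(x\in M^+),\\
B(e_j\otimes y)&=\sum_l e_l\otimes\Bigl(e_{jl}+\frac v2\delta_{lj}\Bigr)y+\sum_l e_l^*\otimes X_{lj}y\qquad(y\in M^-).
\end{split}
\end{equation}
Here $X_{lj}\in\f p^+$ has the weight of $e_le_j$ and $Y_{lj}\in\f p^-$ has the opposite weight; they may be zero.

\begin{lem}\label{partial}
$\partial M^+$ is positive of level $u$, and $\partial M^-$ is negative of level $v$. If $u=p$ and $M^+\in\mc U_p$, then $\partial M^+\in\mc U_p$.
\end{lem}
Proof: A weight vector of $E\otimes M^+$ whose $j$-th coordinate is not in $u/2+\mb Z_{\ge0}$ has the form $e_j^*\otimes x$, where the $j$-th coordinate of $x$ is $u/2$. The operators $e_{lj}$ $(l\ne j)$ and $Y_{lj}$ lower this coordinate, so they kill $x$. By (\ref{B}), $B(e_j^*\otimes x)=0$. Since $B$ preserves weights, $\partial M^+$ is positive of level $u$. The proof for $M^-$ is the same.

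For the last assertion it suffices to take $M^+=\omega_p$. Identify $E$ with the span of the operators $z_l,\partial_l$ on $\omega_1=\mb C[z]$. In case (S) with $p=1$, the usual quadratic formulas for the action of $\f g$ give
$$B(w\otimes x)=\sum_l\bigl(z_l\otimes\partial_l(wx)-\partial_l\otimes z_l(wx)\bigr).$$
Thus $B$ is a composite of $\f g$-maps $E\otimes\omega_1\to\omega_1\to E\otimes\omega_1$. In case (U), $E$ is the sum of the standard module and its dual, and the orthogonal complement of $\f g$ in $\f{sp}(E)$ interchanges them. So $B$ is the sum of the two diagonal blocks of the operator just displayed. For general $p$, $B$ is the sum of these operators over the $p$ factors of $\omega_p$. In every case $B$ factors through a finite multiple of the semisimple module $\omega_p$. Q.E.D.\\

Let $\gamma:(E\otimes M^+)\otimes(E\otimes M^-)\to M^+\otimes M^-$ be contraction by the symplectic form, scaled so that $\langle e_l^*,e_j\rangle=\delta_{lj}$. It is a $\f g$-map. Put
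$$\Psi_j(x\otimes y)=B(e_j^*\otimes x)\otimes B(e_j\otimes y).$$
From (\ref{B}) we obtain
\begin{equation}\label{contract}
\gamma\Psi_j=-\sum_l\Bigl(e_{lj}-\frac u2\delta_{lj}\Bigr)\otimes\Bigl(e_{jl}+\frac v2\delta_{lj}\Bigr)-\sum_lY_{lj}\otimes X_{lj}.
\end{equation}
The sum $\Psi=\sum_j\Psi_j$ is a $\f k$-map from $M^+\otimes M^-$ to $\partial M^+\otimes\partial M^-$ which lowers the degree by $2$. By (\ref{contract}), $\gamma\Psi-D$ is a $\f k$-map which lowers the degree by $4$.

\subsection{The General Theorem}
\begin{defn}
Let $p\in\mb Z_{\ge0}$ and $v\in\mb Z$. We say that $\p i$ satisfies $T^+(p,v)$ if it is a quotient of $M^+\otimes M^-$, with $M^+\in\mc U_p$ and $M^-$ negative of level $v$. Symmetrically, $\pi$ satisfies $T^-(u,q)$ if it is a quotient of $M^+\otimes M^-$, with $M^+$ positive of level $u$ and $M^-\in\bar{\mc U}_q$.
\end{defn}
Interchanging $A$ and $A^*$ interchanges the two conditions. We shall therefore give proofs for $T^+$ only.

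\begin{thm}\label{descent}
Suppose $\pi$ satisfies $T^+(p,v)$. Label its $\f k$-types using the levels $(p,v)$, and let $\sigma$ be a type of $\pi$ with $|\sigma|$ minimal. Then $L_p(\sigma^+)$ occurs in $\omega_p$, and there is a nonzero $\f g$-map
$$L_p(\sigma^+)\otimes N_v^-(\sigma^-)\to\pi .$$
\end{thm}
Proof: Consider all surjections $\tau:M^+\otimes M^-\to\pi$ as in $T^+(p,v)$. To each attach the least degree $e$ in which it is nonzero on the $\sigma$-isotypic part. Choose $\tau$ with $e$ as small as possible.

Suppose $e>|\sigma|$. By Lemma \ref{D} there is a vector $w$ of type $\sigma$ and degree $e$ with $\tau(Dw)\ne0$. The vector $(\gamma\Psi-D)w$ has type $\sigma$ and degree $e-4$, so
$$\tau\gamma(\Psi w)=\tau(Dw)\ne0 .$$
By Lemma \ref{partial}, $\tau\gamma:\partial M^+\otimes\partial M^-\to\pi$ is one of the surjections under consideration. But $\Psi w$ has type $\sigma$ and degree $e-2$, a contradiction. Hence $e=|\sigma|$.

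By Lemma \ref{D} and the choice of $\sigma$, the map $\tau$ vanishes on all vectors of degree less than $e$. By Lemma \ref{gen} (1), it is nonzero on the $\sigma$-isotypic part of some product $F^+\otimes F^-$ of degree $e$, where $F^+$ is the lowest $\f k$-type of an irreducible summand $L$ of $M^+$ and $F^-$ is an irreducible $\f k$-submodule of $M^-$. Lemma \ref{D} shows that $L\cong L_p(\sigma^+)$ and $F^-\cong F_{\sigma^-}^*$.

Let $M_1=U(\f g)F^-$. Let $Y$ be its part of degree less than $|\sigma^-|$, and let $M_0=\Sym(\f p^-)Y$. Since $Y$ is stable under $\f k+\f p^+$, the space $M_0$ is a submodule. Since $\f p^+F^-\subset Y$, the module $M_1/M_0$ is a quotient of $N_v^-(\sigma^-)$. By Lemma \ref{gen} (2), $L\otimes M_0$ is generated by $F^+\otimes Y$, which lies in degrees less than $e$. Therefore $\tau$ induces a nonzero map on $L\otimes(M_1/M_0)$. Q.E.D.

\section{Part II: Mixed Model and Doubling}
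\subsection{Change of Signature}
\begin{thm}\label{mixed}
If $\theta_{p,q}(\pi)\ne0$, then $\pi$ satisfies $T^+(p+r,q-r)$ and $T^-(p-r,q+r)$ for every integer $r\ge0$.
\end{thm}
Proof: Use the mixed model $\omega_{p+r,q+r}=\omega_{p,q}\otimes\omega_{r,r}$. The second factor consists of Schwartz functions on $W^r$, on which $G$ acts linearly. Evaluation at the origin is a nonzero invariant functional. Hence $\pi$ is a quotient of $\omega_{p+r}\otimes\bar\omega_{q+r}$; this is the familiar persistence of theta lifts. Since
$$-\frac{q+r}2-\mb Z_{\ge0}\ \subset\ -\frac{q-r}2-\mb Z_{\ge0},$$
the module $\bar\omega_{q+r}$ is also negative of level $q-r$. Q.E.D.

\subsection{The Doubled Group}
Objects attached to $G^\sq$ carry the superscript $\sq$, and those attached to the second copy of $G$ carry a prime. Thus $A^\sq=A\oplus A'$. Since the form on the second copy of $W$ is negated, $A'_i=A_i^*$ as a module over $\f k$. We label $\f k'$-types by means of $A'$. With this convention $\pi^\vee$, as a $\f g'$-module, contains each type $\sigma$ exactly as often as $\pi$ does. We have
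\begin{equation}\label{cross}
\f p^{\sq+}=\f p^+\oplus{\f p'}^+\oplus\bigoplus_iA_i\otimes A_i' .
\end{equation}
This is the space of symmetric $N\times N$ matrices in case (S), and of all $N\times N$ matrices in case (U).

Let $\mc N^+_u=\Sym(\f p^{\sq+})$ and $\mc N^-_v=\Sym(\f p^{\sq-})$ be the scalar generalized Verma modules of $\f g^\sq$ of levels $u$ and $v$. They are positive and negative of the same levels for $\f g$ and for $\f g'$. By (\ref{cross}) and the Cauchy decomposition of $\Sym(A_i\otimes A_i')$,
\begin{equation}\label{cauchy}
\mc N_u^+/{\f p'}^+\mc N_u^+=\bigoplus_\lambda N_u^+(\lambda)\boxtimes F'_\lambda,\qquad
\mc N_v^-/{\f p'}^-\mc N_v^-=\bigoplus_\mu N_v^-(\mu)\boxtimes {F'_\mu}^*
\end{equation}
as $\f g\oplus\f k'$-modules. Indeed, each multiplicity space for $\f k'$ is a $\f g$-module which is freely generated over $\Sym(\f p^\pm)$ by its part of lowest degree.

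For $p\in\mb Z_{\ge0}$, let $\mc L_p^+$ and $J_p^+$ be the image and kernel of the map $\mc N_p^+\to\omega_p^\sq$ which sends $1$ to the vacuum. The following facts are classical (\cite{kv}, \cite{remarks}).
\begin{itemize}
\item $\mc L^+_p$ is irreducible. It is the space of invariants of $O(p)$, respectively $U(p)$.
\item $J_p^+$ is the ideal generated by the minors of size $p+1$.
\item As a $\f g\oplus\f g'$-module, $\mc L_p^+=\bigoplus L_p(\lambda)\boxtimes L_p'(\lambda)$, summed over the $\lambda$ in (\ref{columns}).
\end{itemize}
Define $\mc L_q^-$ and $J_q^-$ symmetrically.

\subsection{Hua Maps}
Put $\Omega_{u,v}=\mc N_u^+\otimes\mc N_v^-$. Its grading as a tensor product of $\f g'$-modules will be called the {\it second degree}. The action of $\f g$ preserves it. Form the operators (\ref{contract}) for $\f g^\sq$, and sum over the indices belonging to $A'$:
$$Q=\sum_{e_j\in A'}\gamma\Psi_j .$$
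Then $Q$ commutes with $\f k'$. It preserves $Y^+\otimes Y^-$ for any $\f g^\sq$-submodules $Y^\pm$ of the two factors. In (\ref{contract}), the terms of the first sum with $e_l\in A'$ add up to the operator $D'$ of $\f g'$. Every other term lowers the second degree in both factors. Hence
\begin{equation}\label{Q}
Q-D'\ \mbox{ strictly lowers the second degree.}
\end{equation}

\begin{defn}
A Hua map is a $\f g\oplus\f g'$-map $\ell:\Omega_{u,v}\to\pi\boxtimes\pi^\vee$ such that $\ell Q=0$.
\end{defn}
The relation $\ell Q=0$ is a bilinear form of the Hua equations; see Lemma \ref{hua}.

\begin{thm}\label{key}
The space of Hua maps on $\Omega_{u,v}$ has dimension at most one. If $u=p$ and $\pi$ satisfies $T^+(p,v)$, every Hua map vanishes on $J_p^+\otimes\mc N_v^-$. If $v=q$ and $\pi$ satisfies $T^-(u,q)$, every Hua map vanishes on $\mc N_u^+\otimes J_q^-$.
\end{thm}
Proof: Let $\ell$ be a nonzero Hua map. It is surjective, because $\pi\boxtimes\pi^\vee$ is irreducible. Choose a type $\sigma$ of $\pi$ with $|\sigma|$ minimal, and let $F'$ be the $\f k'$-module of type $\sigma$. Put
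$$\mc Y=\Hom_{\f k'}(\pi^\vee,F'),\qquad \mc T=\Hom_{\f g}\bigl(N_u^+(\sigma^+)\otimes N_v^-(\sigma^-),\pi\bigr).$$
For $y\in\mc Y$ let $\ell_y=(1\otimes y)\ell:\Omega_{u,v}\to\pi\boxtimes F'$.

Let $Y^\pm$ be $\f g^\sq$-submodules of the two factors. We claim that $\ell_y$ vanishes on $Y^+\otimes Y^-$ as soon as it vanishes on its part of second degree $|\sigma|$. Only vectors of $\f k'$-type $\sigma$ need be considered. Let $w\in Y^+\otimes Y^-$ have this type and second degree $e>|\sigma|$. By Lemma \ref{D}, $w=D'w_1$ for some $w_1\in Y^+\otimes Y^-$ of the same type and second degree. Then
$$\ell_y(w)=\ell_y\bigl((D'-Q)w_1\bigr),$$
and the claim follows from (\ref{Q}) by induction on $e$.

By the choice of $\sigma$, the map $\ell$ vanishes in second degrees less than $|\sigma|$. By Lemma \ref{gen} (1) for $\f g'$, in second degree $|\sigma|$ it factors through the tensor product of the two quotients (\ref{cauchy}). By Lemma \ref{D}, only the summand $(\lambda,\mu)=(\sigma^+,\sigma^-)$ contributes to $\ell_y$, and $F'$ occurs once in $F'_{\sigma^+}\otimes {F'}^*_{\sigma^-}$. Thus, in second degree $|\sigma|$, the map $\ell_y$ is a fixed projection onto
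$$\bigl(N_u^+(\sigma^+)\otimes N_v^-(\sigma^-)\bigr)\boxtimes F'$$
followed by $\tau_y\otimes1$, for some $\tau_y\in\mc T$ which is linear in $y$ and in $\ell$.

If $\tau_y=0$, the claim gives $\ell_y=0$, and so $y=0$. On the other hand, by Lemma \ref{gen} (2) an element of $\mc T$ is determined on $F_{\sigma^+}\otimes F^*_{\sigma^-}$. By Lemma \ref{D} it kills every constituent of this space except the one copy of $\sigma$. So $\dim\mc T$ is at most the multiplicity of $\sigma$ in $\pi$, which is $\dim\mc Y$. We have shown that
\begin{equation}\label{bij}
y\mapsto\tau_y\ \mbox{ is a bijection }\mc Y\to\mc T\ \mbox{ for every nonzero Hua map.}
\end{equation}
Two isomorphisms between nonzero finite dimensional complex spaces have a nontrivial linear combination which is singular. Hence any two Hua maps are linearly dependent.

Now assume $u=p$ and $T^+(p,v)$. By Theorem \ref{descent} and (\ref{bij}), there is a $y\ne0$ such that $\tau_y$ factors through $L_p(\sigma^+)\otimes N_v^-(\sigma^-)$. Moreover $\sigma^+$ satisfies (\ref{columns}), so $\mc L_p^+/{\f p'}^+\mc L_p^+$ contains $F'_{\sigma^+}$. The image of $J_p^+$ in the summand $N_p^+(\sigma^+)\boxtimes F'_{\sigma^+}$ of (\ref{cauchy}) is therefore a proper submodule, and it maps to zero in $L_p(\sigma^+)\boxtimes F'_{\sigma^+}$. Thus $\ell_y$ vanishes on $J_p^+\otimes\mc N_v^-$ in second degree $|\sigma|$, and by the claim it vanishes on all of it. It follows that $\ell(J_p^+\otimes\mc N_v^-)$ is a proper submodule of $\pi\boxtimes\pi^\vee$. It must be zero. Q.E.D.

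\section{Part III: Zeta Integrals}
\subsection{Products of Sections}
Let $\varphi$ be the Siegel--Weil section of the vacuum of $\omega_1^\sq$, scaled so that $\varphi(1)=1$. It is the inverse square root of the usual factor of automorphy, so it is real analytic and nowhere zero. Its complex powers are defined on the universal cover of $G^\sq$, where $\f g^\sq$ acts by right differentiation.

Let $\Lambda\subset E^\sq$ be the complexified diagonal, a Lagrangian subspace. On the left, $\varphi$ and $\bar\varphi$ transform under $\mathrm{Lie}(P)$ by $\frac12\tr_\Lambda$. On the right, $\varphi$ is killed by $\f p^{\sq-}$ and has $\f k^\sq$-weight $\frac12\tr_{A^\sq}$. By the Leibniz rule we obtain a $\f g^\sq$-map $\Phi_{u,v}$ from $\Omega_{u,v}$ to analytic functions:
$$\Phi_{u,v}(a\otimes b)=(a\varphi^u)(b\bar\varphi^v)\qquad(a\in\Sym(\f p^{\sq+}),\ b\in\Sym(\f p^{\sq-})).$$
By Lemma \ref{gen}, its image is generated by $\varphi^u\bar\varphi^v$.

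\begin{lem}\label{hua}
$\Phi_{u,v}\,Q=0$.
\end{lem}
Proof: Let $f=a\varphi^u$. Define $\xi_f\in\f g^\sq$ by $(\xi_f,\eta)=(\eta f)(1)$. For $w\in E^\sq$, the value of $B(w\otimes f)$ at the identity is $(\xi_f+\frac u2f(1))w$.

Let $h\in\f g^\sq$ act by $1$ on $\Lambda$ and by $-1$ on the antidiagonal. Then $(h,\eta)=\tr_\Lambda\eta$ for $\eta\in\mathrm{Lie}(P)$. Hence $\xi_f-\frac u2f(1)h$ is orthogonal to $\mathrm{Lie}(P)$, and so lies in its nilradical. Both the nilradical and $h+1$ map $E^\sq$ into $\Lambda$. Therefore the value of $B(w\otimes f)$ at the identity lies in $\Lambda$. The same is true for $f=b\bar\varphi^v$.

Since $\Lambda$ is Lagrangian, every function in the image of $\Phi_{u,v}\gamma(B\otimes B)$ vanishes at the identity. This image is a $\f g^\sq$-module of analytic functions on a connected group, so it is zero. Q.E.D.

\begin{lem}[Cayley identity]\label{cayley}
Let $\Delta\in\Sym^N(\f p^{\sq+})$ be the determinant. For some constant $c\ne0$,
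$$\Phi_{u,v}(\Delta\otimes1)=\beta(u)\,\varphi^{u+\kappa}\bar\varphi^{v-\kappa},\qquad\beta(u)=c\,u(u-1)\cdots(u-N+1).$$
\end{lem}
Proof: The element $\Delta$ has weight $\kappa\tr_{A^\sq}$. So $\Delta\varphi^u$ and $\varphi^{u+\kappa}\bar\varphi^{-\kappa}$ transform by the same characters under $\mathrm{Lie}(P)$ on the left and $\f k^\sq$ on the right. By the Iwasawa decomposition they are proportional. The factor $\beta(u)=(\Delta\varphi^u)(1)$ is a polynomial of degree at most $N$. For $u\in\mb Z_{\ge0}$, the function $\varphi^u$ generates a copy of the irreducible module $\mc L_u^+$. Hence $\beta(u)=0$ if and only if $\Delta\in J_u^+$, that is, $u<N$. Q.E.D.

\subsection{Degenerate Principal Series}
For $k\in\mb Z$ put
$$f_k(t)=\varphi^{p_k+t}\bar\varphi^{q_k+t}=\varphi^{p_k}\bar\varphi^{q_k}|\varphi|^{2t}.$$
This is a standard section of $I(s_0+t)$. We quote the following from \cite{kr90}, \cite{lz1}, \cite{lz2}.

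\begin{thm}\label{dps}
The $\f k^\sq$-types of $I(s_0+t)$ have multiplicity one. They are labeled by the integer sequences $\nu_1\ge\dots\ge\nu_N$, the highest weight being $\frac{p-q}2+\kappa\nu$ in each block. The section $f_k$ has label $(k,\dots,k)$. If $t\notin\mb Z$, then $I(s_0+t)$ is irreducible. If $p_k,q_k\ge0$, then $R_k=R(p_k,q_k)$ is generated by $f_k(0)$, and its types are the $\nu$ with at most $p_k$ entries greater than $k$ and at most $q_k$ entries less than $k$.
\end{thm}
A well known consequence is
\begin{equation}\label{sum}
I(s_0)=\sum_{p_k,q_k\ge0}R_k\qquad(m\ge d).
\end{equation}
Indeed, given $\nu$, take the least $k$ for which at most $p_k$ entries exceed $k$. The number of entries less than $k$ is then at most $N-p_{k-1}-1=d-p_k\le q_k$.

\subsection{Orders of Vanishing}
Identify every $\Omega_{u,v}$ with the vector space $\Omega=\Sym(\f p^{\sq+})\otimes\Sym(\f p^{\sq-})$. Write $\Phi_k(t)=\Phi_{p_k+t,q_k+t}$. The action of $\f g^\sq$ and the operator $Q$ depend polynomially on $t$. For $w\in\Omega$, the section $\Phi_k(t)w$ is a finite combination of standard sections with polynomial coefficients. Thus
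$$\zeta_k(t,w)=Z^*(s_0+t)\,\Phi_k(t)w$$
is an entire function with values in a finite dimensional subspace of $\pi\boxtimes\pi^\vee$. Put
$$o_k=\min_{w\in\Omega}\ \ord_{t=0}\zeta_k(t,w),\qquad \ell_k(w)=\lim_{t\to0}t^{-o_k}\zeta_k(t,w).$$
The number $o_k\ge0$ is finite, since $\Phi_k(t)$ is surjective for $t\notin\mb Z$ and $Z^*$ is not identically zero. Take leading coefficients in the equivariance of $Z^*$ and in Lemma \ref{hua}. We see that $\ell_k$ is a nonzero Hua map on $\Omega_{p_k,q_k}$. When $p_k,q_k\ge0$,
\begin{equation}\label{zero}
o_k=0\quad\Longleftrightarrow\quad Z^*(s_0)\mbox{ is nonzero on }R_k .
\end{equation}

\begin{thm}\label{monotone}
If $p_k\ge0$ and $\pi$ satisfies $T^+(p_k,q_k)$, then $o_{k+1}\ge o_k$. If $q_k\ge0$ and $\pi$ satisfies $T^-(p_k,q_k)$, then $o_{k-1}\ge o_k$.
\end{thm}
Proof: Let $w\in\Omega$. By Lemma \ref{gen} (3) there is a polynomial $z(t)$ with values in $U(\f g^\sq)$ such that $\Phi_{k+1}(t)w=z(t)f_{k+1}(t)$. Let
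$$w_1(t)=z(t)(\Delta\otimes1)\in\Omega_{p_k+t,q_k+t}.$$
This is a polynomial with values in $\Omega$. By Lemma \ref{cayley},
$$\beta(p_k+t)\,\zeta_{k+1}(t,w)=\zeta_k(t,w_1(t)).$$
The right side is $t^{o_k}\ell_k(w_1(0))+O(t^{o_k+1})$.

If $p_k\ge N$, then $\beta(p_k)\ne0$ and $\zeta_{k+1}(t,w)$ has order at least $o_k$. Suppose $p_k<N$. Then $\beta$ has a simple zero at $p_k$, and $\Delta\in J^+_{p_k}$. Hence $w_1(0)$ lies in the submodule $J^+_{p_k}\otimes\mc N^-_{q_k}$, and $\ell_k(w_1(0))=0$ by Theorem \ref{key}. So the right side has order at least $o_k+1$, and again $\zeta_{k+1}(t,w)$ has order at least $o_k$. Q.E.D.

\section{Part IV: Nonvanishing and Unitarity}
\subsection{Proof of the Main Theorem}
As a $\f g$-module, $R(p,q)$ is a quotient of a multiple of $\omega_{p,q}$. Therefore any nonzero equivariant map $R(p,q)\to\pi\boxtimes\pi^\vee$ forces $\theta_{p,q}(\pi)\ne0$.

Conversely, suppose $\theta_{p,q}(\pi)\ne0$. By Theorem \ref{mixed}, $\pi$ satisfies $T^+(p_k,q_k)$ for all $k\ge0$ and $T^-(p_k,q_k)$ for all $k\le0$. By Theorem \ref{monotone},
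$$\cdots\ge o_{-2}\ge o_{-1}\ge o_0\le o_1\le o_2\le\cdots .$$
Since $Z^*(s_0)\ne0$, (\ref{sum}) and (\ref{zero}) show that $o_k=0$ for some $k$. Hence $o_0=0$, and $Z^*(s_0)$ is nonzero on $R(p,q)$. Q.E.D.

\subsection{Global Theta Lifts}
Proof of Theorem \ref{global}: We use three results of \cite[Theorems 1.3, 1.4 and Section 11]{gqt}, valid under the hypotheses of the theorem.
\begin{itemize}
\item Conditions (1) and (2) are necessary.
\item If (1) holds, then $L(s+\frac12,\pi\times\chi_V)$ is holomorphic at $s_0$. For factorizable data, the inner product of two theta lifts is a nonzero constant times $L(s_0+\frac12,\pi\times\chi_V)\prod_vZ_v^*(s_0)$. Here $Z_v^*(s_0)$ is evaluated on the local Siegel--Weil section and matrix coefficient, and the product is nonzero for some data if each local functional is nonzero.
\item If the local lift at $v$ is nonzero, and the local pair is not of type (S) or (U), then $Z_v^*(s_0)$ is nonzero on the Siegel--Weil sections of $V_v$.
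\end{itemize}
The Main Theorem extends the last statement to the pairs (S) and (U). So under (1) and (2) some inner product of theta lifts is nonzero. Q.E.D.

\subsection{Signatures and Multiplicity One}
\begin{thm}\label{interval}
Let $p,q\ge0$ be arbitrary. Then $\theta_{p,q}(\pi)\ne0$ if and only if $\pi$ satisfies both $T^+(p,q)$ and $T^-(p,q)$. The set
$$\mc J=\{k\mid p_k,q_k\ge0,\ \theta_{p_k,q_k}(\pi)\ne0\}$$
is an interval.
\end{thm}
Proof: The two conditions are clearly necessary. If both hold, Theorem \ref{key} shows that $\ell_0$ factors through $\mc L_p^+\otimes\mc L_q^-$. This is a direct summand of $\omega^\sq_{p,q}$, so $\pi$ is a quotient of $\omega_{p,q}$. Now let $i<k<j$ with $i,j\in\mc J$. Theorem \ref{mixed} gives $T^+(p_k,q_k)$ from $i$ and $T^-(p_k,q_k)$ from $j$. Hence $k\in\mc J$. Q.E.D.\\

The next proof ends by tensoring $\pi$ with $\pi^\vee$ to reach the trivial representation. This device comes from the work on conservation relations (\cite{kr05}, \cite{sz}).

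\begin{thm}\label{one}
If $\Re(s)\ge0$, then $\dim\Hom_{\f g\oplus\f g'}(I(s),\pi\boxtimes\pi^\vee)=1$.
\end{thm}
Proof: The space contains $Z^*(s)\ne0$. By Lemma \ref{hua} and Theorem \ref{key}, any two of its elements are linearly dependent on the image of a map $\Phi_{u,v}$. This proves the theorem when $I(s)$ is irreducible. Otherwise $s-s_0\in\mb Z$, and after changing $(p,q)$ we may assume $s=s_0$ and $m\ge d$.

Let $\ell$ be an equivariant map. It vanishes on $R_k$ for $k\notin\mc J$. For $k\in\mc J$, the Main Theorem gives $\ell=c_kZ^*(s_0)$ on $R_k$ for a scalar $c_k$. By (\ref{sum}) and Theorem \ref{interval}, it suffices to show that $c_k=c_{k+1}$ for $k,k+1\in\mc J$. We may take $k=0$. Suppose $c_0\ne c_1$.

The map $\ell-c_1Z^*(s_0)$ vanishes on $R_1$ but not on $R_0$. Hence $f_0(0)\notin R_1$. By Theorem \ref{dps} this means $q-\kappa<N$, that is, $d-q\ge0$. By Lemma \ref{gen} (3) there is a surjection $\Omega_{d-q,d-p}\to R_0$ sending $1\otimes1$ to $f_0(0)$. By Lemma \ref{gen} (2), the submodule $J^+_{d-q}\otimes\mc N^-_{d-p}$ is generated by the minors of size $d-q+1$, tensored with $1$. Their label is $(1,\dots,1,0,\dots,0)$ with $q-\kappa$ zeros, which is a type of $R_1$. We thus obtain a nonzero map from $\mc L^+_{d-q}\otimes\mc N^-_{d-p}$ to $\pi\boxtimes\pi^\vee$. Restricting to $\f g$, we see that $\pi$ satisfies $T^+(d-q,d-p)$.

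In the same way, $\ell-c_0Z^*(s_0)$ shows that $d-p-\kappa\ge0$ and gives a nonzero map from $\mc N^+_{d-q+\kappa}\otimes\mc L^-_{d-p-\kappa}$ to $\pi\boxtimes\pi^\vee$. Restrict to $\f g'$ and recall that $A'=A^*$. We see that $\pi^\vee$ satisfies $T^+(d-p-\kappa,d-q+\kappa)$.

The trivial representation is a quotient of $\pi\otimes\pi^\vee$. It therefore satisfies $T^+(r,r+2\kappa)$, where $r=2d-m-\kappa$. For these levels its only type is $(\kappa,\dots,\kappa)$. Theorem \ref{descent} and (\ref{columns}) give $r\ge N$. But $m\ge d$ gives $r\le d-\kappa=N-1$, a contradiction. Q.E.D.

\subsection{Li's Form}
For unitary $\pi$, Li's form on $\omega_{p,q}\otimes\bar\pi$ is
$$(\phi\otimes x,\psi\otimes y)_\pi=\int_G(\omega_{p,q}(g)\phi,\psi)\,(y,\pi(g)x)\,dg .$$
For $a,b\in\mb R^n$, write $a\preceq b$ if every initial partial sum of $a$ is at most the corresponding sum of $b$.

\begin{cor}\label{unitary}
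Suppose $m\ge d$, $\pi$ is unitary, and these integrals converge absolutely. Then $(,)_\pi\ne0$ if and only if $\theta_{p,q}(\pi)\ne0$. In particular, $\theta_{p,q}(\pi)$ is zero or unitary in each of the following cases:
\begin{enumerate}
\item $G=Sp_{2n}(\mb R)$, $n<p\le q$, $\pi$ is unitary, and every leading exponent $\nu$ of $\pi$ satisfies $\Re(\nu)-(\frac m2-n-1)\preceq-\rho$;
\item $m\ge d$ and $\pi$ is tempered.
\end{enumerate}
\end{cor}
Proof: The Siegel--Weil section $f$ of $\phi\otimes\bar\psi$ satisfies $f(g,1)=(\omega_{p,q}(g)\phi,\psi)$. For the same reason $|\varphi(g,1)|\le1$. The standard section through $f$ is $f|\varphi|^{2t}$. By dominated convergence, its zeta integral converges for $\Re(t)\ge0$ and tends to Li's integral as $t\downarrow0$. The local $L$-factor has no zeros. So $(,)_\pi\ne0$ whenever $Z^*(s_0)$ is nonzero on $R(p,q)$, and by the Main Theorem this happens whenever $\theta_{p,q}(\pi)\ne0$.

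Conversely, $(,)_\pi$ factors through the $\f g$-coinvariants of $\omega_{p,q}\otimes\bar\pi$. By \cite{howe} these form a module of finite length, which is zero or has $\theta_{p,q}(\pi)$ as its unique irreducible quotient. If the form is nonzero and positive semidefinite, the quotient by its radical is unitary, hence semisimple, hence equal to $\theta_{p,q}(\pi)$.

In case (1), absolute convergence and positivity are proved in \cite[Corollary 5.1]{he}. For tempered $\pi$ they hold provided the matrix coefficients of $\omega_{p,q}$ are integrable against Harish-Chandra's function $\Xi$; this is the extension of He's argument in \cite[Theorem A.5]{hls}. In the usual coordinates $a_1\ge a_2\ge\dots\ge0$ on the positive chamber, these coefficients are $O(e^{-(m/\kappa)\sum a_i})$. Every coordinate of $\rho$ is at most $(d-1)/\kappa$. So the integrability holds when $m\ge d$. Q.E.D.

\end{document}
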